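# On Universality of Islands around Islands in Area-Preserving Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large integer $q$ the equation
$$F=\Lambda^{-1}\circ F^q\circ\Lambda \tag{1}$$
has an analytic reversible area-preserving solution, in which $\Lambda$ maps an elliptic island onto a member of a chain of $q$ islands around its centre. The solution is a hyperbolic renormalization fixed point with a single expanding eigenvalue $\delta_q\sim\pi\sqrt{q/2}$. The area-preserving Hénon family crosses its stable manifold transversally, and therefore has an infinite $q$-tupling cascade with universal scaling.

The proof uses no computer. It rests on a logarithmic asymmetry between the exponentially small splittings of the two separatrices of an island.

## 1. Introduction

Equation (1) is the conservative counterpart of the Feigenbaum–Coullet–Tresser equation. For $q=2$ it governs period doubling of area-preserving maps [GMVF]. Eckmann, Koch and Wittwer [EKW] constructed a hyperbolic solution with a computer. The rigidity theory of this solution [GJM] also rests on computer estimates, as does the fixed point for the golden invariant circle [AK].

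Gaidashev and Koch [GK] pointed out that no nontrivial universality of a conservative system in dimension greater than one had an analytic proof. They proposed to obtain one through Feigenbaum-like equations in one variable, which were solved in a perturbative range in [G].

For $q>2$, equation (1) describes *islands around islands*: an elliptic point is encircled by $q$ islands, the centre of each is encircled by $q$ smaller ones, and so on. Meiss [Me] found such fixed points and their exponents numerically, and the hierarchy underlies the usual models of transport in a mixed phase space [AFM]. To our knowledge their existence has not been proved for any $q>2$, with or without a computer.

In this paper we prove existence, hyperbolicity and universality for all large $q$. The method does not reach $q=2$, and the threshold for $q$ is not explicit.

For large $q$ the chain lies very close to the separatrices of the parent island. The return map then consists of two kicks, one from each separatrix. These kicks have the same size to leading order, and this is the main difficulty. For even $q$ the return map is almost a square, so the leading coefficient of its own splitting vanishes. For odd $q$ the two kicks cancel.

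We show that the curvature $\varepsilon$ of the twist makes the kicks differ by a relative amount of order $\varepsilon\log q$, and that renormalization reproduces this difference. The operator then reduces to an explicit map of three parameters.

The separatrix map and its local approximation by the standard map go back to Zaslavsky, Filonenko and Chirikov [C]; see [T] for a rigorous use. The study of splitting near complex singularities is due to Lazutkin and Gelfreich [Ge]; see also [FS], [BGM]. The use of positivity to show that a splitting constant is nonzero comes from [S], [GS]. We need estimates that are uniform on complex infinite-dimensional families and cover the two degenerate cases above, so we prove them here.

## 2. Notation. Model maps

All maps are holomorphic. A *cylinder map* has Jacobian $1$, commutes with $x\mapsto x+2\pi$, and satisfies $RFR=F^{-1}$, where $R(x,y)=(-x,y)$. Define the kicks and drifts
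$$V_k(x,y)=(x,\,y+k\sin x),\qquad D^t_\varepsilon(x,y)=\big(x+t\varepsilon^{-1}\log(1+\varepsilon y),\,y\big),$$
and the *models*
$$S_{K,\varepsilon}=V_{K/2}D^1_\varepsilon V_{K/2},\qquad F_{K,\kappa,\varepsilon}=V_{K_+/2}D^{1/2}_\varepsilon V_{K_-}D^{1/2}_\varepsilon V_{K_+/2},\quad K_\pm=\tfrac12K(1\mp\kappa).$$

The map $S_{K,0}$ is conjugate to the standard map. Replacing $K\sin x$ in it by $h^2x-x^2$ gives a map $Q_h$, for which $R$ will mean $(x,y)\mapsto(x,-y)$. The map $Q_h$ is polynomially conjugate to the Hénon map
$$\mathcal H_a(x,y)=(a-x^2-y,\,x),\qquad a=h^4/4-1.$$

We use the weight
$$\varrho_{h,\gamma}(x,y)=|y|+|h|e^{|\operatorname{Im}x|/2}+|\gamma|e^{|\operatorname{Im}x|}.$$
Set
$$h_q=\pi\sqrt{2/q},\qquad \Delta=\pi\sqrt{q/2}=\pi^2/h_q=qh_q/2 .$$
Let $\varrho_q=\varrho_{h_q,\gamma_q}$, where $\gamma_q=0$ for even $q$ and $\gamma_q=h_q/\log q$ for odd $q$.

A function $W$ generates a map $z\mapsto z'$ by $z'-z=(W_y,-W_x)\big(\frac{z+z'}2\big)$. Wherever the midpoint is a coordinate, cylinder maps correspond to functions $W$ that are even and $2\pi$-periodic in $x$. Let $\mathfrak B_q$ be the Banach space of such bounded functions on the convex set $\{\varrho_q<r\}$, normalized by $W(0,0)=0$. We identify maps with their generating functions.

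If $|K|\le10^4h_q^2$, $|\kappa K|\le10^4(h_q^2+\gamma_q)$ and $|\varepsilon|\le1$, then $F_{K,\kappa,\varepsilon}=(x+y,y)+O(\varrho_q^2)$. Fix $r$ small, independently of $q$, so that these models have generating functions $W_{K,\kappa,\varepsilon}$ on $\{\varrho_q<4r\}$.

Adding a small $P\in\mathfrak B_q$ changes the map by $O(\|P\|)$ on $\{\varrho_q<r/2\}$. Conversely, a cylinder map within $\epsilon$ of a model on $\{\varrho_q<3r\}$ has a generating function within $O(\epsilon\log q)$ of that of the model on $\{\varrho_q<2r\}$. The same holds for $S_{K,\varepsilon}$, with $\gamma_q$ replaced by $0$.

Finally, we recall Moser's normal form [M1].

**Lemma 1.** *Consider a uniformly bounded family of area-preserving maps of a fixed bidisc, each fixing $0$ with a multiplier of modulus at least $c>1$. Each map has an area-preserving chart, uniformly bounded on a bidisc of uniform radius, in which it reads*
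$$(\xi_1,\xi_2)\mapsto\big(e^{g(E)}\xi_1,\ e^{-g(E)}\xi_2\big),\qquad E=\xi_1\xi_2. \tag{2}$$

Moser's proof is by majorants, and applies uniformly and to complex coefficients.

Comparing power series shows that an area-preserving germ commuting with (2) has the form (2), with another function in place of $g$. So a reversor $R$ is the swap $\xi_1\leftrightarrow\xi_2$ composed with such a germ. Conjugating by a square root of that germ makes $R$ the swap. The chart is then unique up to sign and depends holomorphically on the map.

## 3. Summary of main results

**Theorem 1.** *For every sufficiently large $q$ there is a compact analytic operator $\mathcal R_qF=\Lambda_F^{-1}\circ F^q\circ\Lambda_F$ on an open subset of $\mathfrak B_q$, where $\Lambda_F$ has constant Jacobian, such that the following holds.*

*i) $\mathcal R_q$ has a real fixed point $F_q$. In suitable analytic area-preserving coordinates, $\Lambda=\Lambda_{F_q}$ is the linear map $\operatorname{diag}(\lambda_q,\mu_q)$.*

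*ii) $F_q$ has an elliptic fixed point inside a closed invariant disc $\mathcal D$. The discs $F_q^j\Lambda\mathcal D$, $0\le j<q$, are disjoint, lie in $\mathcal D$, and encircle the elliptic point with rotation number $1/q$.*

*iii) $D\mathcal R_q(F_q)$ has one simple eigenvalue $\delta_q>1$. The rest of its spectrum lies in a disc about $0$ whose radius tends to $0$ as $q\to\infty$.*

*iv) As $q\to\infty$,*
$$\delta_q\sim\pi\sqrt{q/2},\qquad\lambda_q\sim\sqrt{2/q},\qquad\mu_q<0,\qquad\log|\mu_q|\sim-\pi\sqrt{q/2}.$$

**Theorem 2.** *For every sufficiently large $q$ there is a parameter $a_\infty=-1+\pi^4q^{-2}(1+o(1))$ with the following properties.*

*i) $\mathcal H_{a_\infty}$ has nested closed discs $\mathcal D_0\supset\mathcal D_1\supset\cdots$. The disc $\mathcal D_n$ has period $q^n$, contains an elliptic point $p_n$ of that period, and has area comparable to $|\lambda_q\mu_q|^n$. The rescaled return maps converge exponentially to $F_q$.*

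*ii) For large $n$ there are parameters $a_n$ at which the continuation of $p_n$ has multipliers $e^{\pm2\pi i/q}$, and $\delta_q^n(a_n-a_\infty)$ has a nonzero limit.*

*Statements i) and ii) hold, with the same $F_q,\delta_q,\lambda_q,\mu_q$, in every real analytic family crossing the local stable manifold of $F_q$ transversally. For even $q$ they hold in the standard family, at a parameter $K_\infty\sim2\pi^2/q$.*

As in [EKW], hyperbolicity is asserted within the reversible class. We do not track the period $q^{n+1}$ orbit all the way back to the resonance at $a_n$.

## 4. Separatrix charts. The renormalization operator

**Definition 2.** Let $h\to0$ with $|\arg h|\le c_0$, where $c_0$ is a small absolute constant. An *admissible* map has one of four types.

- **(Q)** $Q_h$.
- **(S)** $S_{K,\varepsilon}$, with $h^2=K$ and $\gamma=0$.
- **(E)** $F_{K,\kappa,\varepsilon}$, with $|\kappa|\le1$, $h^2=K$ and $\gamma=0$.
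- **(O)** $F_{K,\kappa,\varepsilon}$, with $\gamma=\kappa K/4$ and $h^2=K-\gamma^2$, where $|\arg\gamma|\le c_0$, $\gamma/h\to0$ and $h^2/\gamma\to0$.

Put $L=\log(1/K)$ in (S) and (E), and $L=\log(1/\gamma)$ in (O). We require $s=\varepsilon L$ to satisfy $|s|\le1$. In (Q), $s=0$. In the last three types we also admit cylinder maps within $O(h^4)$ of the model on $\{\varrho<r'\}$, where $\varrho=\varrho_{h,\gamma}$ and $r'>0$ is fixed.

All estimates are uniform over admissible maps. We write $\tilde O(X)$ for $O(|h|^{-C}X)$ with some constant $C$.

**Lemma 3.** *In types (S), (E), (O), the map differs by $(O(\varrho^3),O(\varrho^4))$ from the time-one map of*
$$H=\tfrac12y^2-\tfrac16\varepsilon y^3+K(\cos x-1)+\tfrac12\gamma^2\sin^2x .$$
*In type (O) this holds after an area-preserving change of coordinates commuting with $R$.*

*Proof.* Since $\varrho\ge|h|$, it suffices to treat the models. Give $y$ and $\gamma e^{\pm ix}$ weight 1, and $Ke^{\pm ix}$ weight 2. All maps below are convergent series in these quantities. A Poisson bracket of terms of weights $j,l$ has weight $j+l-1$. So in the Baker–Campbell–Hausdorff formula we may discard double brackets, which have weight at least 4. In the symmetric composition $S_{K,\varepsilon}$ the single brackets cancel, which settles (S).

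For the other types put $k=\kappa K/4$ and write
$$F_{K,\kappa,\varepsilon}=\big(V_{K/4}\,V_{-k}D_\varepsilon^{1/2}V_k\,V_{K/4}\big)\circ\big(V_{K/4}\,V_kD_\varepsilon^{1/2}V_{-k}\,V_{K/4}\big).$$
Up to weight 4, the factors are the time-$\frac12$ maps of $H_1+B$ and $H_1-B$. Here $H_1=H-\frac12\varepsilon\gamma^2y\sin^2x$, and $B=ky\sin x$ plus terms of higher weight. On functions the composition acts as $\exp(X_{H_1}+\frac14[X_{H_1},X_B]+\cdots)$, where $X$ denotes the Hamiltonian vector field.

In (E) the bracket has weight 4. In (O) it is removed by conjugation with the time-$\frac14$ map of $\gamma y\sin x$. The substitution $y\mapsto y+\frac12\varepsilon\gamma^2\sin^2x$ then turns $H_1$ into $H$ up to weight 4. Both changes commute with $R$. $\square$

In type (Q) take $H=y^2/2-h^2x^2/2+x^3/3$. Taylor's formula gives the error $(O(\varrho^5),O(\varrho^6))$, where now $\varrho=|h|+|x|^{1/2}+|y|^{1/3}$.

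With $\varepsilon=0$, the flow of $H$ has a separatrix $(X(\tau),Y(\tau))$, where $Y=X'$. Its nearest singularities are $\pm\tau_*$, and its energy scale is $h^\nu$:

| type | $X(\tau)$ | $\tau_*$ | $\nu$ |
|---|---|---|---|
| (Q) | $\frac32h^2\cosh^{-2}(h\tau/2)$ | $i\pi/h$ | 6 |
| others | $2\arctan e^{h\tau+i\beta}+2\arctan e^{h\tau-i\beta}$, with $\tan\beta=\gamma/h$ | $i(\pi/2-\beta)/h$ | 2 |

Put $\eta=|e^{2\pi i\tau_*}|$.

We now construct charts along the true separatrices. Rescale to $(x,y/h)$, or to $(x/h^2,y/h^3)$ in type (Q). Then $F^N$, with $N=\lceil1/|h|\rceil$, is $O(h^2)$-close to the time-$Nh$ map of the rescaled flow. Apply Lemma 1 to $F^N$ at its saddle. Since $F$ commutes with $F^N$, it has the form (2), with $g=h(1+O(|h|^2+|E|))$. Put $\tilde h=g(0)$.

Write $dx\wedge dy=c_h\,d\xi_1\wedge d\xi_2$. Near the upper ($+$) and lower ($-$) unstable branches define $(t,I)$ by
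$$\xi_1=\xi_\pm e^{g(E)t},\qquad I=c_h\int_0^Eg .$$
These coordinates preserve area, and $F(t,I)=(t+1,I)$. Extend them by iteration to charts $\Phi_\pm(t,I)$. Choose the constants $\xi_\pm$ so that $\Phi_\pm(0,0)$ is the point where the branch first crosses $\operatorname{Fix}R$. In type (Q) there is one loop, and we set $\xi_-=\xi_+$.

The charts $\Phi_\pm$ do not change if $(\xi_1,\xi_2)$ is multiplied by a constant. They therefore depend only on $F$, and do so holomorphically.

The stable charts are $\Phi^s_\pm=R\Phi_\pm R_0$, where $R_0(t,I)=(-t,I)$. The transition maps
$$\Psi_\pm=(\Phi_\pm^s)^{-1}\Phi_\pm$$
commute with $t\mapsto t+1$, and $R_0\Psi_\pm$ is an involution. In the variables $(ht,I/h^\nu)$ they are uniformly bounded on a fixed bidisc. By (2), a passage near the saddle is given by
$$F^n\Phi^s_\pm(t,I)=\Phi_\mp\Big(t+n+\frac1{g(E)}\log\frac E{\xi_+\xi_-},\ I\Big). \tag{3}$$
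Put $A=-c_h\tilde h\xi_+\xi_-$. Then $E/(\xi_+\xi_-)=-(I/A)(1+O(E))$. The quotient $A/h^\nu$ tends to $72$ in type (Q) and to $32$ otherwise.

Define the splitting amplitudes
$$\theta_\pm=-2\int_0^1(I\circ\Psi_\pm)(t,0)\sin2\pi t\,dt .$$
The next proposition is proved in Section 7 and the appendices.

**Proposition 4.** *For admissible maps the following holds.*

*i) If $\operatorname{Im}t=O(\log|1/h|)$ and $I=\tilde O(\eta)$, then*
$$\Psi_\pm(t,I)=\big(t+\tilde O(\eta),\ I-\theta_\pm\sin2\pi t+\tilde O(\eta^2)\big).$$

*ii) We have $\theta_\pm=e^{2\pi i\tau_*}\big(\Theta e^{\mp2\pi s/3}+o(1)\big)$. According to the type, $\Theta$ is a constant $\Theta_Q$, $\Theta_S$, $\Theta_O$, or a holomorphic function $\Theta_E(\kappa)$.*

*iii) The numbers $\Theta_Q,\Theta_S,\Theta_O$ and $\Theta_E'(0)$ are nonzero. For the unperturbed model $F_{K,0,\varepsilon}$ we have $\theta_\pm=0$.*

**Corollary 5.** *Let $|h|^2\asymp1/q$, and let $F$ be of type (S), (E) or (O), with generating function within $q^{-5}$ of the model. Suppose $q^{-1/2}\lesssim|s|=o(1)$, and in type (E) also $q^{-1/2}\lesssim|\kappa|=o(1)$. Then*
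$$\theta_\pm=e^{2\pi i\tau_*}\Theta\,(1+o(1)),\qquad\frac{\theta_--\theta_+}{\theta_-+\theta_+}=\frac{2\pi}3s\,(1+o(1)),$$
*where $\Theta$ stands for $\kappa\Theta_E'(0)$ in type (E).*

*Proof.* For the unperturbed model let $f(s)=\theta_+e^{-2\pi i\tau_*}$, divided by $\kappa$ in type (E). By ii), iii) and the maximum principle in $\kappa$, $f$ converges uniformly on $|s|\le1$ to a nonzero multiple of $e^{-2\pi s/3}$. Its derivatives converge too.

Conjugation by $(x,y)\mapsto(-x,-y)$ exchanges the separatrices and replaces $\varepsilon$ by $-\varepsilon$. So $\theta_-$ corresponds to $f(-s)$, which proves the claim for the model.

The quantities $\theta_\pm e^{-2\pi i\tau_*}$ stay bounded under perturbations of norm $q^{-2}$. By Cauchy's estimate, a perturbation of norm $q^{-5}$ changes them by $O(q^{-3})$, which is negligible. $\square$

The operator is defined in three steps.

**i)** Put $w=Ae^{-\tilde hq/2}$ and $\varepsilon'=\tilde h/4\pi$. In the charts $\Phi_\pm$ introduce new variables by
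$$x=2\pi t+x_0,\qquad I=-w(1+\varepsilon'y),\qquad x_0\in\{0,\pi\}.$$
Set
$$K'_+=\frac{e^{ix_0}\theta_+}{\varepsilon'w},\quad K'_-=(-1)^q\frac{e^{ix_0}\theta_-}{\varepsilon'w},\quad K'=K'_++K'_-,\quad\kappa'=\frac{K'_--K'_+}{K'}. \tag{4}$$
On each connected family below, $x_0$ is chosen so that $K'>0$ for real maps.

**ii)** In the chart $\Phi_+$ the reversor is $R_0\Psi_+$. The map $M_0=(\mathrm{id}+\Psi_+)/2$ conjugates it to $R_0$, that is, to $R$ in the new variables. It sends the area form to $m\,dx\wedge dy$, with $m$ even and periodic in $x$. Let $M$ be $M_0$ followed by $(x,y)\mapsto(x,\int_0^ym)$. Then $M$ preserves area and still conjugates the reversor to $R$.

**iii)** Set $\Lambda_F=\Phi_+\circ M^{-1}$ and $\mathcal R_qF=\Lambda_F^{-1}F^q\Lambda_F$. This is a cylinder map, and $\det D\Lambda_F=-\varepsilon'w/2\pi$.

We also need a one-passage operator $\mathcal R^\flat$. It is applied to $Q_h^n$ with $n=q$, or to $-S_{K,0}^n$ with $n=q/2$. The construction is the same, with $w=Ae^{-\tilde hn}$, $\varepsilon'=\tilde h/2\pi$ and a single kick $K'=e^{ix_0}\theta_+/(\varepsilon'w)$.

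**Proposition 6.** *Let $F$ be admissible, with $|h|^2\asymp1/q$, $\eta\le e^{-2\sqrt q}$ and $q^{-C}\le|w|/\eta\le q^C$. Then*
$$\mathcal R_qF=F_{K',\kappa',\varepsilon'}+O(e^{-\sqrt q}),\qquad\text{respectively}\qquad\mathcal R^\flat F=S_{K',\varepsilon'}+O(e^{-\sqrt q}).$$
*This holds wherever $|y|\le1$, $|\operatorname{Im}x|\le2\log q$, and each kick amplitude is at most $e^{-|\operatorname{Im}x|}$.*

*Proof.* By Proposition 4 i), in the new variables $\Psi_\pm$ are kicks up to $\tilde O(\eta)$. Hence $M=V_{K'_+/2}+\tilde O(\eta)$. By (3), a passage with $n=q/2$ adds $(2\pi/\tilde h)\log(1+\varepsilon'y)+\tilde O(\eta)$ to $x$, so it is $D^{1/2}_{\varepsilon'}+\tilde O(\eta)$.

For odd $q$ the two passages take $(q\pm1)/2$ steps. They carry extra translations by $\pm\pi$, which change the sign of the middle kick. Composing these maps proves the first formula. The second is obtained in the same way. $\square$

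## 5. The fixed point

Put
$$\varepsilon_q=h_q/4\pi,\qquad\chi_q=\tfrac{2\pi}3\varepsilon_qL_q,$$
where $L_q=\log q$ for even $q$ and $L_q=\frac12\log q$ for odd $q$. Introduce parameters $b$ and $z=(z_1,z_2,z_3)\in\mathbb C^2\times\mathfrak B_q$ by
$$K=h_q^2e^{2b},\qquad\kappa^{(-1)^q}=\chi_qe^{z_1},\qquad\varepsilon=\varepsilon_qe^{z_2},\qquad\pi_q(b,z)=W_{K,\kappa,\varepsilon}+q^{-5}z_3 .$$
Fix $c\ll c_0$, and let
$$Z^+=\{\operatorname{dist}(z_j,[-2,2])<c\ \ (j=1,2),\ \ \|z_3\|<1\},$$
$$Z=\{\operatorname{dist}(z_1,[-2,2])\le c/2,\ \ \operatorname{dist}(z_2,[-1,1])\le c/4,\ \ \|z_3\|\le1/2\}.$$

For $|b|<c$ and $z\in Z^+$, the map $\pi_q(b,z)$ has type (E) if $q$ is even. If $q$ is odd it has type (O), with $|\gamma|\asymp h_q/\log q$. In both cases $L=L_q(1+o(1))$, and Corollary 5 applies. In particular $K'\ne0$.

By (4), $(\kappa')^{(-1)^q}=(\theta_--\theta_+)/(\theta_-+\theta_+)$ and
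$$\log K'=\tilde hq/2+2\pi i\tau_*+O(\log q).$$
The parameters of the image are therefore holomorphic functions satisfying
$$b'=\Delta\big(\sinh b+o(1)\big),\qquad z_1'=z_2+o(1),\qquad z_2'=b+o(1). \tag{5}$$

Let $\mathcal A=\{-\log q<\operatorname{Re}b'<1,\ |\operatorname{Im}b'|<1\}$. By Rouché's theorem, for $b'\in\mathcal A$ and $z\in Z^+$ the first equation has a unique solution $b=\mathcal B(b',z)=o(1)$.

At this solution $|w|/\eta$ lies between two powers of $q$, and $\eta=e^{-\Delta(1+o(1))}$. Proposition 6 applies on $\{\varrho_q<3r\}$ and gives $z_3'=o(1)$. Thus renormalization takes the form
$$b=\mathcal B(b',z)=o(1),\qquad z'=\mathcal Z(b',z)=(z_2,0,0)+o(1). \tag{6}$$
For $|b'|\le\frac12$ and $z\in Z$, Cauchy's estimates show that the $o(1)$ terms have $o(1)$ derivatives. From (5), $\partial_{b'}\mathcal B=(1+o(1))/\Delta$.

The parametrization $\pi_q$ is redundant, but $\iota(F)=(b',z')$ depends only on $F$. We have $\mathcal R_q=\pi_q\iota$, while (6) describes $\iota\pi_q$. These two operators have corresponding fixed points, with the same nonzero spectrum. Both are compact, because images extend boundedly to $\{\varrho_q<2r\}$.

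*Proof of Theorem 1.* Use the norm $\max(|b|,|z_1|,2|z_2|,\|z_3\|)$. By (6), $(\mathcal B,\mathcal Z)$ maps $\{|b|\le c/2\}\times Z$ into itself with Lipschitz constant $\frac12+o(1)$. Its fixed point $(b_*,z_*)=o(1)$ is real by uniqueness, and gives $F_q$.

An eigenvector $(\dot b,\dot z)$ with eigenvalue $\rho$ satisfies
$$\dot b=\rho\,\mathcal B_{b'}\dot b+\mathcal B_z\dot z,\qquad\rho\dot z=\rho\,\mathcal Z_{b'}\dot b+\mathcal Z_z\dot z .$$
Fix $\rho_0>0$. The operator $\mathcal Z_z$ is $o(1)$-close to a fixed nilpotent one. So for $|\rho|\ge\rho_0$ the second equation gives $\dot z=o(1)\dot b$, uniformly in $\rho$. The characteristic equation becomes $1=(1+o(1))\rho/\Delta+o(1)$. By Rouché's theorem it has exactly one root, which is simple and equals $\Delta(1+o(1))$. This proves iii).

On a fixed complex bidisc containing $[0,2\pi]\times[-r/3,r/3]$,
$$\partial_x\Lambda=\frac{h_q}\pi\big((1,0)+o(1)\big),\qquad\partial_y\Lambda=\tilde O(\eta),$$
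because $Y(0)\sim2h$. So $\Lambda$ is a contraction. Its multipliers satisfy $\lambda_q\sim h_q/\pi$ and $\lambda_q\mu_q=-\varepsilon'w/2\pi$, which gives iv).

Since $-\lambda_q<\mu_q<0$, there are no resonances, and Poincaré's theorem linearizes $\Lambda$. The linearizing map extends injectively to the bidisc by iteration. Its Jacobian is $\Lambda$-invariant, hence constant. This proves i).

We prove ii) in a form that also applies along renormalization orbits. Let $F$ be real and let $F'$ be its renormalization. As $q\to\infty$, $F'$ tends to $(x+y,y)$ on a fixed complex annulus. By Moser's twist theorem [M2], it has invariant graphs near $y=\pm r/4$.

Map the region between these graphs by $\Lambda_F$ and take its $F$-orbit. By (3) this is an embedded invariant annulus following the inner side of the separatrix loop. Let $\mathcal D(F)$ be the closed disc bounded by its outer boundary. For a cylinder map, $\mathcal D(F)\subset(0,2\pi)\times(-r/8,r/8)$.

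In the chart $\Lambda_F$, the map $F$ is the translation $x\mapsto x+2\pi$. Hence each orbit in the annulus visits $\Lambda_F\{0\le x<2\pi\}$ once per turn. The disc $\Lambda_F\mathcal D(F')$ lies in this set and returns to itself after one turn of $q$ steps. Its first $q$ images are therefore disjoint and follow one another around the annulus.

Finally, the model fixes $(\pi,0)$, and there
$$2-\operatorname{tr}DF_{K,\kappa,\varepsilon}=K-K_+K_-/4=K(1+o(1)). \tag{7}$$
This elliptic point survives the exponentially small error in Proposition 6. $\square$

## 6. Cascades in the Hénon and standard families

A *horizontal disc* is the graph of a holomorphic map $z:\{|b|<c\}\to Z$.

**Lemma 7.** *After two renormalization steps the Hénon family contains a real horizontal disc. For even $q$, so does the standard family.*

*Proof.* Apply $\mathcal R^\flat$ to $Q_h$ with $h=h_qe^b$. By Proposition 4,
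$$b'=\tfrac12\log(K'/h_q^2)=2\Delta(\sinh b+o(1)).$$
So a region where $b=o(1)$ is mapped univalently onto $|b'|<c$. By Proposition 6 the images have type (S), with $\varepsilon'=2\varepsilon_q(1+o(1))$.

Now apply $\mathcal R_q$. As in (5), $b''=\Delta(\sinh b'+o(1))$, and we restrict to $|b''|<c$. Corollary 5 with $s\sim2\varepsilon_q\log q$ gives $z''=(\log2,0,0)+o(1)$ for even $q$, and $z''=(\log4,0,0)+o(1)$ for odd $q$. This is a horizontal disc.

For the standard family, $\mathcal R^\flat$ gives $b'=\Delta(\sinh b+o(1))$ and again $\varepsilon'\sim2\varepsilon_q$. Restrict to $K'$ near $h_{2q}^2$ and apply $\mathcal R_{2q}$. The result is a rescaling of $S_{K,0}^{q^2}$, and $z''=(\log2,-\frac12\log2,0)+o(1)$. $\square$

*Proof of Theorem 2.* We follow the usual passage from hyperbolicity to scaling [CEL].

Given a horizontal disc and $b'\in\mathcal A$, the equation $b=\mathcal B(b',z(b))$ has a unique solution $b=\varphi(b')$. The function $\varphi$ is univalent, with derivative $(1+o(1))/\Delta$. The image is the graph $z'=\mathcal Z(b',z(\varphi(b')))$ over $\mathcal A$, which contains a horizontal disc.

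By (6), this graph transform contracts the supremum distance by $\frac12+o(1)$. So the successive discs, and their functions $\varphi_n$, converge exponentially. The limit disc is the unstable manifold of the fixed point, and its function satisfies $\varphi'(b_*)=1/\delta_q$.

The compositions $\varphi_0\circ\cdots\circ\varphi_{n-1}$ shrink to a single real point $b_\infty$. Its renormalizations converge exponentially to the fixed point. The crossing of the stable manifold is transversal, since the tangent vector is expanded at every step. In Lemma 7 the initial value of $h$ is $h_q(1+o(1))$, which gives the stated asymptotics of $a_\infty$ and $K_\infty$.

Pull the discs $\mathcal D(\cdot)$ of Section 5 back by the successive changes of coordinates. This gives the discs $\mathcal D_n$ and the points $p_n$. The Jacobians of these changes converge exponentially to $\lambda_q\mu_q$. This proves i).

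By (7), on each graph over $\mathcal A$ the equation $2-\operatorname{tr}=4\sin^2(\pi/q)$ has a unique simple real solution
$$\hat b_n=-\tfrac12\log(q/2)+o(1).$$
These solutions converge to a point different from $b_*$.

Write $\varphi_0\circ\cdots\circ\varphi_{n-1}(\hat b_n)-b_\infty$ using the product of the divided differences of the $\varphi_j$. None of these vanishes. The $j$-th equals $\delta_q^{-1}(1+O(\vartheta^j+\vartheta^{n-j}))$ for some $\vartheta<1$, and it converges as $n\to\infty$ when either $j$ or $n-j$ is fixed. So the product, multiplied by $\delta_q^n$, has a nonzero limit. This proves ii).

By the inclination lemma, any analytic family transversal to the local stable manifold contains a horizontal disc after finitely many renormalizations. The same argument then applies to it. $\square$

## 7. Splitting of separatrices

By the symmetry $(x,y)\mapsto(-x,-y)$, it suffices to treat the upper separatrix. Put $\Gamma(t)=\Phi_+(t,0)$ and $\Gamma^s(t)=R\Gamma(-t)$. Define
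$$d(t)=\operatorname{Im}\tau_*-|\operatorname{Im}t|,\qquad p(t)=\operatorname{Re}t-\frac{\operatorname{Re}\tau_*}{\operatorname{Im}\tau_*}\operatorname{Im}t,\qquad\ell=d+|p| .$$
Thus $p$ is the horizontal displacement from the segment $[-\tau_*,\tau_*]$, and $\ell$ is comparable to the distance from $\pm\tau_*$. The constants are chosen in the following order: $C_*$ large, $c_0$ small, $d_0$ large. The next lemma is proved in Appendix A.

**Lemma 8.** *i) There are local coordinates $(\mathcal T,H)$ on the region $d(\mathcal T)\ge d_0/2$, $|p(\mathcal T)|\le2C_*/|h|$, $|H|\ll\ell^{-\nu}$. In them $R(\mathcal T,H)=(-\mathcal T,H)$, the area form is $m\,d\mathcal T\wedge dH$ with $|m|\asymp1$, and*
$$F(\mathcal T,H)=\big(\mathcal T+1+O(\ell^{-2}+\ell^\nu|H|),\ H+O(\ell^{-\nu-3})\big). \tag{8}$$

*ii) For $d(t)\ge d_0$ and $-C_*/|h|\le p(t)\le d(t)$,*
$$\mathcal T(\Gamma(t))=t+O(\ell^{-1}),\qquad H(\Gamma(t))=O(\ell^{-\nu-2}). \tag{9}$$

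We also need an estimate for functions that are nearly periodic. Put $\mathcal L_1=\partial$ and $\mathcal L_2=\partial^3+4\pi^2\partial$.

**Lemma 9.** *Let $f$ be holomorphic for $|p|\le1$, $y_1\le\operatorname{Im}t\le y_2$. At height $y$, let $f_0(y)$ be the maximum of $|f|$, and $f_1(y)$ the maximum of $|f(t+1)-f(t)|$ over $-1\le p(t)\le0$. Then for $k=1,2$, $|p(t)|\le\frac12$ and $y_1+1\le\operatorname{Im}t\le y_2-1$,*
$$|\mathcal L_kf(t)|\lesssim\sum_{j=1,2}f_0(y_j)e^{-2\pi k|y_j-\operatorname{Im}t|}+\int_{y_1}^{y_2}f_1(y)e^{-2\pi k|y-\operatorname{Im}t|}dy .$$

*Proof.* Apply $\mathcal L_k$ to Cauchy's formula with kernel $\pi\cot\pi(t'-t)$, on the parallelogram of width one whose midline passes through $t$. The new kernel is a multiple of $\sin^{-2k}\pi(t'-t)$. It is periodic, so the two long sides combine into an integral of $f(t'+1)-f(t')$. $\square$

### 7.1. Proof of part i) of Proposition 4

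Consider $t$ in the sector $|p|\le d/4$, $d\ge2d_0$. Write $\Gamma^s=(\mathcal T^s,H^s)$. By symmetry it satisfies (9) on the disc of radius $d/4$ about $t$. Define area-preserving coordinates
$$\sigma=(\mathcal T^s)^{-1}(\mathcal T),\qquad J=(\mathcal T^s)'(\sigma)\int_{H^s(\sigma)}^Hm(\mathcal T,H')\,dH' .$$
They are valid for $|J|\ll d^{-\nu}$, and $F(\sigma,0)=(\sigma+1,0)$. Area preservation gives $\partial_J(J\circ F)=1$ on $J=0$. By Cauchy's estimates,
$$F(\sigma,J)=\big(\sigma+1+O(d^\nu)J,\ J+O(d^\nu)J^2\big).$$

In these coordinates write $\Gamma(t)=(t+\alpha(t),J(t))$. Then $\alpha(0)=J(0)=0$. By (9), $\alpha=O(d^{-1})$ and $J=O(d^{-\nu-2})$. Moreover
$$\alpha(t+1)-\alpha(t)=O(d^\nu)J(t),\qquad J(t+1)-J(t)=O(d^\nu)J(t)^2=O(d^{-2})J(t). \tag{10}$$

Let $\mathsf J$ be the supremum of $e^{2\pi d}|J|$ over $|p|\le1$, $d\ge d_1$. Lemma 9 with $k=1$ gives
$$|J'|\le C(e^{2\pi d_1}+\mathsf J/d_1)e^{-2\pi d}\qquad(|p|\le\tfrac12,\ d\ge d_1+1),$$
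with $C$ independent of $d_1$. Integrate from $0$, and extend to $|p|\le1$ by (10). We obtain $\mathsf J\le C(e^{2\pi d_1}+\mathsf J/d_1)$. For a large fixed $d_1$ this gives $J=O(e^{-2\pi d})$.

Lemma 9 and (10) now give $\alpha'=O(d^{\nu+1}e^{-2\pi d})$ and $\mathcal L_2J=O(d^{\nu+1}e^{-4\pi d})$. Integrating from $0$, by variation of constants in the second case, we find
$$\alpha=O(d^{\nu+1}e^{-2\pi d}),\qquad J=j_0+j_+e^{-2\pi it}+j_-e^{2\pi it}+O(d^{\nu+1}e^{-4\pi d}), \tag{11}$$
with $j_0,j_\pm=O(\eta)$. By (10) these estimates extend to the whole sector.

Near $t=0$, the change from $(\sigma,J)$ to the chart $\Phi^s_+$ preserves area and fixes the line $J=0$ pointwise. It therefore has the form $(\sigma+\tilde O(J),J+\tilde O(J^2))$. Consequently
$$\Psi_+(t,0)=\big(t+\tilde O(\eta),\ J(t)+\tilde O(\eta^2)\big).$$
Since $\det D\Psi_+=1$, the second component has $I$-derivative $1+\tilde O(\eta)$ at $I=0$.

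Finally, $(R_0\Psi_+)^2=\mathrm{id}$ gives $J(t)+J(-t)=\tilde O(\eta^2)$. Thus $j_0$ and $j_++j_-$ are $\tilde O(\eta^2)$. This proves i), with $\theta_+=2ij_++\tilde O(\eta^2)$. $\square$

### 7.2. Proof of part ii) of Proposition 4

Take a sequence of admissible maps of one type along which $s$ converges, and also $\kappa$ in type (E).

In type (Q) the maps converge to $Q_0$. In the other types put $x=\pi+iL+iu$. Then $K\sin x\to e^u/2i$ in (S) and (E). In (O), $\gamma\sin x\to e^u/2i$ and $K\sin x\to0$. Since $\varepsilon\to0$, the maps converge to an *inner map* which depends only on the type and, in (E), on $\kappa$.

By the formulas of Appendix A, $T=\mathcal T-\tau_*-is/3$ and $H$ converge to coordinates that depend only on the type:
$$T=-2x/y\ \ \text{(Q)},\qquad e^u=-4/T^2\ \ \text{(S), (E)},\qquad e^u=2/(iT)\ \ \text{(O)}. \tag{12}$$
The shift $is/3$ is the limit of the term $\varepsilon(x-\pi)/3$ in $\mathcal T$. In (O), formula (12) refers to the coordinates of Lemma 3.

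By Montel's theorem, a subsequence of $\Gamma(\tau_*+is/3+T)$ converges to a parametrized invariant curve of the inner map. This curve satisfies (9), with $\ell\asymp|T|$.

Such a curve is unique. Indeed, let $(\delta T_j,\delta H_j)$ be the difference of two of them at $T-j$. By (9),
$$\mathsf S=\sup_{j\ge j_1}\big(j|\delta T_j|+j^{\nu+2}|\delta H_j|\big)<\infty .$$
By (8) and Cauchy's estimates,
$$|\delta H_j-\delta H_{j+1}|\lesssim j^{-\nu-3}|\delta T_{j+1}|+j^{-3}|\delta H_{j+1}|,$$
$$|\delta T_j-\delta T_{j+1}|\lesssim j^{-2}|\delta T_{j+1}|+j^\nu|\delta H_{j+1}| .$$
Summing from infinity gives first $|\delta H_j|\lesssim\mathsf Sj^{-\nu-3}$, and then $|\delta T_j|\lesssim\mathsf Sj^{-2}$. Hence $\mathsf S\lesssim\mathsf S/j_1$, so $\mathsf S=0$ for large $j_1$. The stable curve is unique for the same reason.

The limit of $J$ therefore depends only on the inner map. By (11) it has the form
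$$J(T)=\frac\Theta{2i}e^{-2\pi iT}+O(d^{\nu+1}e^{-4\pi d}),\qquad d=-\operatorname{Im}T, \tag{13}$$
where
$$\Theta=\lim2ij_+e^{-2\pi i(\tau_*+is/3)}=\lim\theta_+e^{-2\pi i\tau_*+2\pi s/3}.$$
The sequence was arbitrary, so ii) holds uniformly. The function $\Theta_E$ and the limit curves are holomorphic in $\kappa$, being locally uniform limits. $\square$

## Appendix A: A-priori bounds on the separatrices

We prove Lemma 8.

**i)** In types (S), (E), (O), put $T_1=\tau-\tau_*$ and $T_2=T_1-2i\beta/h$. Then
$$e^{iX}=\tanh\frac{hT_1}2\,\tanh\frac{hT_2}2,\qquad Y=-ih\Big(\frac1{\sinh hT_1}+\frac1{\sinh hT_2}\Big).$$
In the upper half of the region, $\operatorname{Im}T_1<0$. Also $\beta/h$ is zero or has small argument. Hence $|T_2|\asymp|T_1+T_2|\asymp|T_1|+|\beta/h|$.

For small $c_0$, the numbers $hT_j$ stay in a compact subset of the strip $|\operatorname{Im}|<\pi$. It follows that
$$|Y|\asymp\ell^{-1},\qquad\varrho(X,Y)\lesssim\ell^{-1},\qquad|X-\pi|\le|L|+O(1).$$
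The lower half is symmetric.

Use the local chart $(x,y)=(X(\tau),(1+\zeta)Y(\tau))$ with $\zeta$ small, and set
$$\mathcal T=\tau+\varepsilon(x-\pi)/3=\tau+O(1).$$
Here $dx\wedge dy=Y^2d\tau\wedge d\zeta$ and $H=Y^2(\zeta+\zeta^2/2)-\varepsilon y^3/6$. So $(\mathcal T,H)$ are coordinates with $|m|\asymp1$, and
$$y=Y+\varepsilon Y^2/6+O(\ell^{-3}+\ell|H|).$$
Along the flow of $H$,
$$\dot{\mathcal T}=(Y^{-1}+\varepsilon/3)(y-\varepsilon y^2/2)=1+O(\ell^{-2}+\ell^2|H|).$$
The error in Lemma 3 changes $\mathcal T$ by $O(\ell^{-2})$ and $H$ by $O(\ell^{-5})$. This gives (8).

In type (Q), use $(x,y)=(1+\zeta)(X,Y)$ and $\mathcal T=\tau$. Then $|X|\asymp\ell^{-2}$, $|Y|\lesssim\ell^{-3}$, and
$$H=\zeta(1+\zeta)^2X^3/3,\qquad dx\wedge dy=(1+\zeta)(X^3/3)\,d\tau\wedge d\zeta .$$
Along the flow, $\dot\tau=1+3\zeta$. The error $(O(\ell^{-5}),O(\ell^{-6}))$ changes $\tau$ by $O(\ell^{-2})$ and $H$ by $O(\ell^{-9})$. This gives (8).

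**ii)** For large $C_*$, the points $\Gamma(t)$ with $0\le p(t)+C_*/|h|\le1$ lie on the local unstable manifold. Its linearizing parametrization depends in a Lipschitz way on $F^N$. The branch crosses $\operatorname{Fix}R$ transversally, so the normalization at $t=0$ does too.

Hence, in the rescaled variables, these points are $O(h^2)$-close to the corresponding points on the separatrix of $H$. On that separatrix $H=0$ and $\mathcal T=t+O(h)$, as one sees by integrating $\dot{\mathcal T}$ along a path on which $\ell\asymp1/|h|$. Thus (9) holds on this initial strip.

Now iterate (8) along horizontal lines. In the stated region $\ell(t-j)\gtrsim\ell(t)+j$. So the increments of $H$ sum to $O(\ell^{-\nu-2})$, and then those of $\mathcal T-t$ sum to $O(\ell^{-1})$. For large $d_0$ these bounds keep the orbit inside the chart, which closes the induction. $\square$

## Appendix B: The splitting constants do not vanish

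We prove part iii) of Proposition 4.

The model $F_{K,0,\varepsilon}$ is the square of the reversible map $V_{K/4}D^{1/2}_\varepsilon V_{K/4}$. This map also has the form (2), so it acts in our charts as $t\mapsto t+\frac12$. Hence $\Psi_\pm$ commutes with this shift, and $\theta_\pm=0$. In particular $\Theta_E(0)=0$.

Suppose now that $\Theta=0$ for some inner map. By (13) and (10), $J$ and the increments of $\alpha$ are $O(d^Ce^{-4\pi d})$. Since $\alpha\to0$ as $d\to\infty$, Lemma 9 gives $\alpha=O(e^{-2\pi d})$. So near the negative imaginary axis the unstable and stable inner curves differ by $O(e^{-2\pi d})$.

If $\Theta_E'(0)=0$, Cauchy's estimate in $\kappa$ gives the same conclusion for the $\kappa$-derivatives of these curves at $\kappa=0$. We show that each of these conclusions is impossible.

**A Fourier transform.** Let $f=(f^u,f^s)$ be a pair of holomorphic functions on the lower left and lower right quadrants, enlarged so that they overlap in a vertical half-strip. Assume that both equal $c/T+O(|T|^{-2})$, with the same $c$, and that $f^u-f^s=O(e^{-\omega d})$. For $\xi<\omega$, $\xi\ne0$, set
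$$\hat f(\xi)=\lim_{d\to\infty}\frac1{2\pi}\int_{\operatorname{Im}T=-d}f(T)e^{i\xi T}dT,$$
using $f^u$ on the left half of the line and $f^s$ on the right half.

By Cauchy's theorem, the integral at height $-d$ differs from the limit by $O(e^{(\xi-\omega)d}/(\omega-\xi))$. Consequently $\hat f$ vanishes for $\xi<0$, is continuous on $(0,\omega)$, and satisfies
$$|\hat f(\xi)|\le C/(\omega-\xi). \tag{14}$$

The transforms of $1/(iT)$ and $-1/T^2$ are $1$ and $\xi$. Taking $d=1/\xi$ shows that a term $O(|T|^{-k})$, $k\ge2$, contributes $O(\xi^{k-1})$ as $\xi\to0$. Differentiation becomes multiplication by $-i\xi$, and the unit shift becomes multiplication by $e^{-i\xi}$.

Products become convolutions over $[0,\xi]$. To see this, apply the $L^2$ convolution theorem on the line $\operatorname{Im}T=-d$. By the error bound above, the negative frequencies there have $L^2$ norm $O(e^{-\omega d})$. They contribute nothing in the limit.

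**Type (Q).** Here $\omega=2\pi$, and
$$x(T+1)-2x(T)+x(T-1)=-x(T)^2,\qquad x=-6/T^2+O(|T|^{-4}).$$
So $4\sin^2(\xi/2)\,\hat x=\hat x*\hat x$, and $\hat x\sim6\xi$ near $0$. The function $\hat x$ is real, by the symmetry $T\mapsto-\bar T$ that exchanges the two curves.

At a first zero of $\hat x$ the convolution would be positive, so $\hat x>0$ on $(0,2\pi)$. The convolution is then bounded below near $2\pi$. Hence $\hat x\gtrsim(2\pi-\xi)^{-2}$, contradicting (14).

**The remaining types.** Rescale $T$ so that one drift takes unit time. Then $\omega=2\pi$ in (S), and $\omega=\pi$ in (E) and (O). Let $u_0,u_1$ be the values of the original coordinate $u$ at the outer and middle kicks. They satisfy
$$u_{1-j}(T+1)+u_{1-j}(T-1)-2u_j(T)=-v_j(T),\qquad v_j=k_je^{u_j}.$$
The coefficients $(k_0,k_1)$ are $(\frac12,\frac12)$ in (S), where $u_0=u_1$. They are $(\frac{1-\kappa}8,\frac{1+\kappa}8)$ in (E), and $(-\frac12,\frac12)$ in (O).

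Write $u_1=U+\tilde U$, $u_0=U-\tilde U$, and likewise $v_1=v+\tilde v$, $v_0=v-\tilde v$. Let $\mathsf A,\mathsf B,\mathsf M,\mathsf N$ be the transforms of $iU',\tilde U,v,\tilde v$. They exist by (9) and (12), and are real by the same symmetry. The difference equations and the identities $v_j'=u_j'v_j$ give
$$4\sin^2\tfrac\xi2\;\mathsf A=\xi\mathsf M,\qquad\xi\mathsf M=\mathsf A*\mathsf M+(\xi\mathsf B)*\mathsf N, \tag{15}$$
$$4\cos^2\tfrac\xi2\;\mathsf B=\mathsf N,\qquad\xi\mathsf N=\mathsf A*\mathsf N+(\xi\mathsf B)*\mathsf M. \tag{16}$$

*Type (S).* Here $\mathsf B=\mathsf N=0$, $\mathsf A(0+)=2$ and $\mathsf M\sim2\xi$. As before, $\mathsf A$ and $\mathsf M$ remain positive on $(0,2\pi)$. Then $\mathsf A\gtrsim(2\pi-\xi)^{-2}$, contradicting (14).

*Type (O).* By (12), $\mathsf A(0+)=1$ and $\mathsf N(0+)=2$. The left equations in (15) and (16) show that $\mathsf M$ and $\mathsf B$ are also positive near $0$. None of the four functions can have a first zero in $(0,\pi)$. Hence $\mathsf N$ is bounded below near $\pi$, and $\mathsf B\gtrsim(\pi-\xi)^{-2}$, contradicting (14).

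*Type (E).* At $\kappa=0$ we have $u_0=u_1$, so $\mathsf A,\mathsf M>0$ on $(0,\pi)$ as in (S). The $\kappa$-derivatives $\dot{\mathsf B},\dot{\mathsf N}$ satisfy (16). By (9) and Cauchy's estimate, $\partial_\kappa\tilde U=O(|T|^{-2})$. Therefore
$$\partial_\kappa\tilde v=v(1+\partial_\kappa\tilde U)=-2/T^2+O(|T|^{-4}),$$
and $\dot{\mathsf N}\sim2\xi$. The same argument gives $\dot{\mathsf B}\gtrsim(\pi-\xi)^{-2}$, contradicting (14). $\square$
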